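\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{rema}[lemma]{Remark}
\newtheorem{exa}[lemma]{Example}

\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfv}{\mathfrak{v}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\msW}{\mathscr{W}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbL}{\mathbb{L}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbV}{\mathbb{V}}
\newcommand{\mbZ}{\mathbb{Z}}
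\newcommand{\Mbar}{\overline{\mathfrak{M}}}
\newcommand{\Op}{\mathfrak{Op}}
\newcommand{\Dop}{\mathfrak{Op}^{\mathrm{Zzz}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[$W$-algebras and dormant opers]{$W$-algebras and cohomological field theory for dormant opers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple group of adjoint type and $p$ a prime greater than its Coxeter number. We prove that the direct image of the structure sheaf of the moduli stack of dormant $G$-opers is a vector bundle on $\Mbar_{g,r}$, and that this bundle is the reduction modulo $p$ of a bundle of coinvariants of the simple principal $W$-algebra of level $-h^\vee+h^\vee/p$. The identification respects the gluing of curves. Consequently, Wakabayashi's $2$d TQFT of dormant opers extends to all such pairs $(G,p)$, and it is the degree zero part of a semisimple cohomological field theory, which we determine in every degree.
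\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A dormant $G$-oper is a $G$-oper in characteristic $p$ whose $p$-curvature is zero. The numbers of dormant opers on pointed curves obey the gluing rules of a conformal field theory. The aim of this paper is to identify that theory, for every simple $G$, at the level of vector bundles on the moduli stack of curves.

\subsection*{0.1}
Mochizuki \cite{Mo} proved that the stack of dormant $\mathrm{PGL}_2$-opers is finite and flat over $\Mbar_{g,r}$ and described its degree. Joshi and Pauly \cite{JP} proved finiteness for $\mathrm{PGL}_n$ on a smooth curve. Wakabayashi \cite{Wak2} developed the theory for general $G$ and pointed stable curves, and obtained Joshi's formula for the degree when $G=\mathrm{PGL}_n$, $r=0$ and $p>n\max\{g-1,2\}$.

Our starting point is \cite{Wak1}. Under a hypothesis $(*)_G$ of the form $p>2h$, Theorem A of that paper gives a stack of dormant $G$-opers which is finite over $\Mbar_{g,r}$ and has a virtual fundamental class. Theorem B of that paper states that the push-forwards of these classes form a semisimple $2$d TQFT $\Lambda_G$. It assumes the stronger hypothesis $(**)_G$, which allows only the types $A$, $B$, $C$, and its proof goes through generic \'etaleness. Later work treats type $D$ \cite{Wak3}, the structure constants for $\mathrm{PGL}_n$ with $p\le7$ \cite{MW}, a duality between the types $B$ and $C$ \cite{Wak4}, and the genera of one-dimensional moduli spaces for $\mathrm{PGL}_2$ \cite{AMW}.

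\subsection*{0.2}
Let $G$ be simple of adjoint type, with rank $\ell$, Coxeter number $h$ and dual Coxeter number $h^\vee$. \emph{Our only hypothesis is $p>h$.} The possible radii of a dormant oper at a marked point are indexed by
\[
\Delta:=\{\mu\in\check\rho+\check Q\mid 0<\alpha(\mu)<p\text{ for all positive roots }\alpha\},
\]
where $\check Q$ is the coroot lattice (cf. \S\,\ref{ss:radii}). Put $\varepsilon:=\check\rho$ and $\mu^*:=-w_0\mu$. For $2g-2+r>0$ and $\vec\mu\in\Delta^r$, let
\[
\pi:\Dop_{g,\vec\mu}\longrightarrow\Mbar_{g,r}
\]
be the stack of pointed stable curves with a dormant $G$-oper of radii $\vec\mu$. The first result is preparatory.

\begin{intthm}[cf. \S\,\ref{ss:flat}]\label{A}
The morphism $\pi$ is finite, flat and a local complete intersection. Whenever the virtual class of \cite{Wak1} is defined, it is the fundamental class.
\end{intthm}

We write $\deg_g(\vec\mu)$ for the degree of $\pi$. It counts, with multiplicities, the dormant opers on any pointed stable curve. Generic \'etaleness is neither used nor asserted in this paper.

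\subsection*{0.3}
Put
\[
R:=\mbZ_{(p)},\qquad \hbar:=p/h^\vee,\qquad \kappa:=-h^\vee+\hbar^{-1}.
\]
The simple principal $W$-algebra $\mcW_\kappa$ of $\mfg=\mathrm{Lie}(G)$ is a rational vertex algebra in characteristic zero. Its simple modules $M_\mu$ are also indexed by $\Delta$. Its central charge and the conformal weight of $M_\mu$ are
\[
\mathsf c=\ell-\frac{12\,|\check\rho-\hbar\rho|^2}{\hbar},\qquad
\mathsf a_\mu=\frac{|\mu-\hbar\rho|^2-|\check\rho-\hbar\rho|^2}{2\hbar}.
\]
By the work of Damiolini, Gibney and Tarasca \cite{DGT1,DGT2}, the coinvariants of $\bigotimes_iM_{\mu_i}$ form a vector bundle $\mbV_g(\vec\mu)$ on $\Mbar_{g,r,\mbQ}$, whose dual is the bundle of conformal blocks. Here is our main result.

\begin{intthm}[cf. Theorem \ref{local} and \S\,\ref{ss:proofB}]\label{B}
\begin{itemize}
\item[(i)] Each $M_\mu$ has a natural $R$-lattice $M_{\mu,R}$ whose reduction modulo $p$ is the coordinate ring of the scheme of dormant $G$-opers of radius $\mu$ on the formal disc.
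\item[(ii)] These lattices generate a vector bundle $\mbV_g(\vec\mu)_R$ on $\Mbar_{g,r,R}$ with generic fiber $\mbV_g(\vec\mu)$, and there is a canonical isomorphism
\[
\mbV_g(\vec\mu)_R\otimes_R\mbF_p\;\cong\;\pi_*\mcO_{\Dop_{g,\vec\mu}}.
\]
\item[(iii)] The factorization isomorphisms of the bundles $\mbV_g(\vec\mu)$ extend to isomorphisms over $R$. Modulo $p$ they are given by gluing dormant opers.
\end{itemize}
\end{intthm}

\subsection*{0.4}
The theory $\Lambda_G$ records the rank of $\pi_*\mcO$. Theorem \ref{B}, together with \cite{DGT3,MOPPZ}, determines its whole Chern character. For $\mu,\nu\in\check\rho+\check Q$, put
\[
s_{\mu\nu}:=p^{-\ell/2}\sum_{w\in W}\mathrm{sgn}(w)\exp\bigl(-2\pi\sqrt{-1}\,h^\vee(w\mu,\nu)/p\bigr).
\]

\begin{intthm}[cf. \S\,\ref{ss:proofC}]\label{C}
The classes $\ch(\pi_*\mcO_{\Dop_{g,\vec\mu}})$ form a semisimple $l$-adic CohFT with basis $\Delta$, metric $\delta_{\mu\nu^*}$ and flat identity $\varepsilon$. They are equal to
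\[
e^{\mathsf c\lambda/2}\sum_{\Gamma,\nu}\frac{1}{|\Aut\Gamma|}\,\Phi_{\Gamma*}\Biggl(\prod_{i=1}^re^{\mathsf a_{\mu_i}\psi_i}\prod_v\deg_{g_v}(\vec\nu_v)\prod_{\{b,b'\}}\frac{1-e^{\mathsf a_{\nu(b)}(\psi_b+\psi_{b'})}}{\psi_b+\psi_{b'}}\Biggr).
\]
The degree zero part is a semisimple $2$d TQFT. It coincides with $\Lambda_G$ whenever the latter is defined, and it is given by
\begin{equation}\label{verlinde}
\deg_g(\vec\mu)=\sum_{\nu\in\Delta}|s_{\varepsilon\nu}|^{2-2g}\prod_{i=1}^r\frac{s_{\mu_i\nu}}{s_{\varepsilon\nu}}.
\end{equation}
\end{intthm}

In the first formula, $\lambda$ is the Hodge class, and $\Gamma$ runs over the stable graphs of type $(g,r)$, with gluing maps $\Phi_\Gamma$. The function $\nu$ labels the half-edges by elements of $\Delta$ so that $\nu(b')=\nu(b)^*$ on each edge $\{b,b'\}$. The $i$-th leg has label $\mu_i$, and $\vec\nu_v$ lists the labels at the vertex $v$.

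\subsection*{0.5}
The proof of Theorem \ref{B} has three steps. Since $\hbar\equiv0$ modulo $p$, reduction modulo $p$ is a classical limit, and the universal $W$-algebra becomes the ring of functions on opers. In \S\,\ref{s:W} we show that the singular vector of level $\kappa$ becomes a component of the $p$-curvature. In \S\,\ref{s:coinv} we deduce a surjection from $\pi_*\mcO$ onto the reduction of the coinvariants, and hence an inequality between two sets of fusion coefficients. In \S\,\ref{s:fusion} we prove the opposite inequality when one radius is $\check\rho+\check\theta$. The Perron--Frobenius theorem then forces equality for all radii.

Several ingredients have known models. In characteristic zero, the classical limit of $W$-algebras is due to Feigin and Frenkel, and the coinvariants of commutative vertex algebras were described by Beilinson and Drinfeld; see \cite{FBZ}. Our finiteness argument is that of \cite[Appendix]{BT} and \cite{Wak2}, and the dimension count behind Theorem \ref{A} is a variant of the one in \cite[\S\,4]{Wak1}. Counting monodromy-free opers by weighted degrees goes back to \cite{FFR}. For centers of affine vertex algebras in characteristic $p$, see \cite{ATV,DL}, and for general sheaves of coinvariants in characteristic $p$, see \cite{Gr}; these three papers are not used below.

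\subsection*{Notation and Conventions}
A bar over a module or an element denotes reduction modulo $p$. Stacks without a subscript $R$ or $\mbQ$ are over $\mbF_p$. Points, lengths and cohomology are taken over an algebraic closure $k$ of $\mbF_p$.

We take $G$ split over $R$, with Borel subgroup $B=TN$, opposite Borel subgroup $TN_-$, and Weyl group $W$ with longest element $w_0$. Let $\Phi^+$ be the set of positive roots, $\alpha_i$ the simple roots, $\theta$ the highest root, $\check\alpha$ the coroot of $\alpha$, and $\rho,\check\rho$ the Weyl vectors. In the simply laced case, all roots are called long and all coroots short. Choose Chevalley vectors with $[e_\alpha,f_\alpha]=\check\alpha$, put $f:=\sum_if_{\alpha_i}$, and let $\mfg=\bigoplus\mfg_i$ be the grading by height. We normalize the invariant form by $(\theta,\theta)=2$ and use it to identify $\mft$ with $\mft^*$. As $p>h$, this form is perfect, $p$ divides neither $|W|$ nor $h^\vee$, we have $\mft=\check Q\otimes R$, and $\mfg_k$ is a simple Lie algebra.

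We use Kostant's theory in the following form (cf. \cite[\S\,3]{Ri}). The map $\ad f$ is injective on $\mfb_k$. There is a decomposition $\mfg=[f,\mfg]\oplus\mfv$, where $\mfv$ has a basis $v_j\in\mfg_{d_j-1}$ with $2=d_1\le\dots\le d_{\ell-1}<d_\ell=h$ and $v_\ell=e_\theta$. Conjugation gives $N\times(f+\mfv)\cong f+\mfb$, and the elements of $f+\mfb$ have centralizers of dimension $\ell$. The adjoint quotient $\chi:\mfg\to\mfc=\mft/W$ restricts to an isomorphism $f+\mfv\cong\mfc$. The corresponding facts hold for Levi subgroups. Let $P_j$ be the invariant polynomial with $P_j(f+\sum u_iv_i)=u_j$.

\section{The moduli stack of dormant opers}\label{s:moduli}

This section proves Theorem \ref{A}. We include the foundational arguments, because \cite{Wak2} assumes a larger characteristic for general $G$.

\subsection{Canonical forms}\label{ss:canonical}
Let $(X,x_1,\dots,x_r)$ be a pointed nodal curve over an $\mbF_p$-scheme $S$. Let $\omega$ be its dualizing sheaf and $\Omega:=\omega(\sum x_i)$. In terms of a local generator $\partial$ of $\Omega^{-1}$, an oper is an operator $\nabla=\partial+A$ with $A\in f+\mfb\otimes\mcO_X$, taken modulo $N(\mcO_X)$. Gauge transformations act by
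\[
y\cdot(\partial+A)=\partial+\Ad(y)A-\partial(y)y^{-1}.
\]
The usual induction on height uses only $\mfb=[f,\mfn]\oplus\mfv$ and the injectivity of $\ad f$ on $\mfn$. It shows that $N(\mcO_X)$ acts freely and that each orbit contains a unique \emph{canonical form} $\partial+f+u$, where $u=\sum u_jv_j$.

Give $u_j$ and all its derivatives the \emph{degree} $d_j$. To replace $\partial$ by $a\partial$, one multiplies the operator by $a$, applies $\check\rho(a)$, and returns to the canonical form. The result is
\begin{equation}\label{change}
u_j\longmapsto a^{d_j}u_j+(\text{terms of degree}<d_j).
\end{equation}
Thus the sheaf of opers is an iterated torsor under the sheaves $\Omega^{d_j}$.

On a stable curve, $H^1(\Omega^{d_j})=0$. Hence the stack $\Op_{g,r}$ of all opers is, locally on $\Mbar_{g,r}$, an affine space of dimension
\[
\mathsf N:=\sum_jh^0(\Omega^{d_j}).
\]
Splitting the \v Cech cocycles in \eqref{change} successively, we find coordinates $z_{jn}$ of degree $d_j$ in which the universal oper has $u_j=\sum_nz_{jn}\phi_{jn}+(\text{terms of degree}<d_j)$. Here $(\phi_{jn})_n$ is a basis of $H^0(\Omega^{d_j})$.

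\subsection{Finiteness and radii}\label{ss:radii}
Let $E$ be the $G$-bundle of an oper. The $p$-curvature $\psi=\nabla_\partial^{\,p}-\nabla_{\partial^p}$ is a horizontal section of $\mfg_E\otimes\Omega^p$, where $\Omega^p$ has its canonical connection. In a canonical form,
\begin{equation}\label{leading}
P_j(\psi)=u_j^p+(\text{terms of degree}<pd_j).
\end{equation}
Indeed, for a scalar $s$, the element $\check\rho(s)^{-1}$ transforms $\partial+f+\sum s^{d_j}u_jv_j$ into $\partial+sA$, where $A=f+u$. The $p$-curvature of the latter is a polynomial in $s$ with top term $s^pA^{[p]}$, and $P_j(A^{[p]})=P_j(A)^p$.

The sections $\phi_{jn}^p$ are linearly independent on each fiber, since the fibers are geometrically reduced. By \eqref{leading}, the ideal of the dormant locus in $\Op_{g,r}$ locally contains an element $z_{jn}^p+(\text{terms of lower degree})$ for each $(j,n)$. So this locus is finite over $\Mbar_{g,r}$.

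At a marked point take $\partial=t\partial_t$, so that $\partial^p=\partial$. The residue $A_0=f+u(0)$ of a dormant oper satisfies $A_0^{[p]}=A_0$. Hence $u_j(0)^p=u_j(0)$, and $A_0$ is locally constant on $S$. Being regular and fixed by $[p]$, it is conjugate to a regular element of $\mft(\mbF_p)$. Now $\mft(\mbF_p)=(\check\rho+\check Q)/p\check Q$, and the closed alcove $\{0\le\alpha\le p\}_{\alpha\in\Phi^+}$ is a fundamental domain for $W\ltimes p\check Q$. Therefore $\chi(A_0)=\chi(-\mu)$ for a unique $\mu\in\Delta$, which we call the \emph{radius}. In the notation of \cite{Wak1}, this radius is the point $\chi(-\mu)$ of $\mfc$.

At a node $xy=0$ take $\partial=x\partial_x-y\partial_y$. A canonical form is then a pair of canonical forms on the branches with the same value at the node, and dormancy can be tested on the branches. Consequently, for the gluing maps $\Phi_{\rm loop}$ and $\Phi_{\rm tree}$,
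\begin{equation}\label{gluing}
\Phi_{\rm loop}^*\Dop_{g+1,\vec\mu}=\coprod_{\nu\in\Delta}\Dop_{g,(\vec\mu,\nu,\nu^*)},\qquad
\Phi_{\rm tree}^*\Dop_{g_1+g_2,(\vec\mu_1,\vec\mu_2)}=\coprod_{\nu\in\Delta}\Dop_{g_1,(\vec\mu_1,\nu)}\times\Dop_{g_2,(\vec\mu_2,\nu^*)}.
\end{equation}

\subsection{Flatness}\label{ss:flat}

\begin{lemma}\label{obstruction}
For a dormant oper on a pointed stable curve $X$ over $k$, the space $H$ of horizontal global sections of $\mfg_E\otimes\Omega^p$ has dimension at most $\mathsf N$.
\end{lemma}

\begin{proof}
Let $C$ be a component of the normalization, of genus $g_C$, and let $D$ be the divisor of its $n$ special points. Let $F:C\to C'$ be the relative Frobenius, $D'$ the reduced image of $D$, and $\mcG:=F_*(\mfg_E)^\nabla$.

First, $H^0(\mcG)=0$. Indeed, $\mfg_E$ is filtered with quotients $\mfg_i\otimes\Omega^i$. The lowest nonzero component of a global section lies in height $i\ge0$, since $\deg\Omega|_C>0$. If the section is horizontal, this component is killed by $\ad f$, which is impossible.

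At a point of $D$, the operator $\nabla_{t\partial_t}$ equals its $p$-th power. So $\mfg_E$ has a local frame of eigenvectors $b_i$ with eigenvalues $-a_i$, where $0\le a_i<p$, and the $t^{a_i}b_i$ form a frame of $\mcG$. The nonzero $a_i$ form $|\Phi^+|$ pairs with sum $p$. Hence $\deg\mcG=-n|\Phi^+|$. In the dual frame, the horizontal sections of $\mfg_E^\vee(-D)$ have the basis $t^{p-a_i}b_i^\vee$, so they form the sheaf $\mcG^\vee(-D')$. As $\mfg_E\cong\mfg_E^\vee$ and $\Omega^p|_C=F^*\omega_{C'}(D')$, we obtain
\[
H^0(C,\mfg_E\otimes\Omega^p(-D))^\nabla=H^0(C',\mcG^\vee\otimes\omega_{C'})=H^1(C',\mcG)^\vee.
\]
By Riemann--Roch, the dimension of this space is
\[
(g_C-1)\dim\mfg+n|\Phi^+|=\sum_j\bigl((2d_j-1)(g_C-1)+(d_j-1)n\bigr)=\sum_j\chi(C,\Omega^{d_j}(-D)).
\]
Finally, the value of an element of $H$ at a node or a marked point centralizes the residue. If $X$ has $\delta$ nodes, it follows that
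\[
\dim H\le\ell(r+\delta)+\sum_{C,j}\chi(C,\Omega^{d_j}(-D))=\sum_j\chi(X,\Omega^{d_j})=\mathsf N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $(\mcO,\mfm)$ be the local ring of an \'etale chart of $\Op_{g,r}$ at a dormant $k$-point, and let $J$ be the ideal generated by the coefficients of $\psi$. Over $\mcO/\mfm J$, the horizontal section $\psi$ is an element of $H\otimes J/\mfm J$. By Lemma \ref{obstruction} and Nakayama's lemma, $J$ is generated by $\mathsf N$ elements. The stack $\Op_{g,r}$ is smooth of relative dimension $\mathsf N$, and the dormant locus is finite over the base. So these elements form a regular sequence on the fiber, and $\pi$ is flat and a local complete intersection.

The obstruction theory of \cite[Theorem 4.2.1]{Wak1} is given by a surjection from a vector bundle of rank $\mathsf N$ onto $J/J^2$. Since $J/J^2$ is free of rank $\mathsf N$, this surjection is an isomorphism. Thus the virtual class is the fundamental class.
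\end{proof}

\section{The $W$-algebra modulo $p$}\label{s:W}

After recalling the theory in characteristic zero, we construct the lattices $M_{\mu,R}$ and prove Theorem \ref{B}, (i).

\subsection{Results in characteristic zero}\label{ss:zero}
We follow \cite[Chap.\,15]{FBZ} and \cite{KRW}, working over $\mbQ$. Let $C$ be the Drinfeld--Sokolov complex of the universal affine vertex algebra $V^\kappa(\mfg)$, for the character $\hbar^{-1}(f,-)$ of $\mfn$. It is generated by currents $J^x$ ($x\in\mfg$) and odd fields $\varphi_\alpha,\varphi^\alpha$ ($\alpha\in\Phi^+$) of cohomological degrees $-1,1$. Its differential $d$ is the zero mode of
\[
\sum_\alpha\bigl(J^{e_\alpha}-\hbar^{-1}(f,e_\alpha)\bigr)\varphi^\alpha-\frac12\sum_{\alpha,\beta,\gamma}c_{\alpha\beta}^\gamma\,\varphi^\alpha\varphi^\beta\varphi_\gamma,
\]
where the $c_{\alpha\beta}^\gamma$ are the structure constants of $\mfn$. Let $\widehat J^x$ be $J^x$ plus the standard combination of the fields ${:}\varphi^\alpha\varphi_\beta{:}$, and put $j^x:=\hbar\widehat J^x$.

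Let $C_-$ be generated by the $j^x$ ($x\in\mfb_-$) and the $\varphi^\alpha$, and let $C_+$ be generated by the $j^x$ ($x\in\mfn$) and the $\varphi_\alpha$. These are subcomplexes, and the inclusion $C_-\subset C$ is a quasi-isomorphism. The universal $W$-algebra is
\[
\mcW^\kappa=H^0(C)=\ker(d:C_-^0\to C_-^1).
\]
It is freely generated by fields of conformal weights $d_1,\dots,d_\ell$. For $x,y\in\mfb_-$ we have
\begin{equation}\label{bracket}
[j^x_{(m)},j^y_{(n)}]=\hbar\bigl(j^{[x,y]}_{(m+n)}+m\,\delta_{m+n,0}\,(x,y)\bigr).
\end{equation}
The conformal structure gives an action on $C_-^0$ of the group $\Aut$ of coordinate changes $\phi$ of the formal disc. For $x\in\mfg_{-i}$, the field $j^x$ transforms as a differential of weight $i+1$, except that for $i=0$ there is the additional term
\begin{equation}\label{anomaly}
-(\check\rho-\hbar\rho,x)\,\phi''/\phi'
\end{equation}
(cf. \cite[Theorem 2.4]{KRW}).

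Setting $j^x=0$ for $x\in\mfn_-$ maps $C^0_-$ onto a Heisenberg vertex algebra. For $\mu\in\Delta$, consider its Fock module with highest weight vector $1_\mu$, where $j^x_{(0)}1_\mu=(x,\check\rho-\mu)1_\mu$ for $x\in\mft$. Let $M_\mu$ be the simple quotient of the $\mcW^\kappa$-submodule generated by $1_\mu$. Its central character has Harish-Chandra parameter $\rho-\hbar^{-1}\mu$. We grade it so that $1_\mu$ has degree zero.

The level $\kappa$ is nondegenerate principal admissible, with numerator $h^\vee$ and denominator $p$. We use the following results.

\begin{itemize}
\item[(W1)] The maximal submodule of $V^\kappa(\mfg)$ contains a nonzero vector of degree $p$ and $T$-weight $\theta$ which is killed by $\mfn+t\mfg[[t]]$ \cite{KW1}. The reduction of the simple quotient of $V^\kappa(\mfg)$ is $\mcW_\kappa$ \cite{Ar1}.
\item[(W2)] The algebra $\mcW_\kappa=M_\varepsilon$ is rational, $C_2$-cofinite and self-contragredient. Its simple modules are the $M_\mu$ ($\mu\in\Delta$), and the contragredient of $M_\mu$ is $M_{\mu^*}$ \cite{Ar2,Ar3,FKW}. The graded dimension of $M_\mu$ is $\prod_{n\ge1}(1-q^n)^{m_n-\ell}$, where $m_n$ is the multiplicity of $n$ as an eigenvalue of $\ad\mu$ on $\mfg_k$ \cite{Ar1,FKW,KW2}.
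\item[(W3)] The modular $S$-matrix is a scalar multiple of $(s_{\mu\nu})_{\mu,\nu\in\Delta}$ (\cite[\S\,4]{FKW}, \cite[Corollary 8.4]{AvE}). The characters of the fusion ring are $M_\mu\mapsto s_{\mu\nu}/s_{\varepsilon\nu}$ for $\nu\in\Delta$ \cite{Hu}.
\end{itemize}

In these references, the modules are indexed by the coweights in the open alcove, modulo the alcove symmetries given by the coweight lattice modulo $\check Q$. Since $p$ is prime to the order of that group, each orbit meets $\check\rho+\check Q$ exactly once. For these representatives, the phase $\exp(2\pi\sqrt{-1}(\rho,\mu+\nu))$ in the published $S$-matrix is constant. The product in (W2) is the character formula rewritten by the affine denominator identity.

\subsection{The integral form}
Let $C_R\subset C$ be the vertex $R$-subalgebra generated by $\hbar J^x$, $\hbar\varphi_\alpha$ and $\varphi^\alpha$. Define $C_{\pm,R}$ in the same way, using the $j^x$. These lattices have PBW bases, and $d$ preserves $C_R$. All brackets of generators are divisible by $\hbar$, so the reductions are free supercommutative algebras.

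We regard the reduction of $\hbar J^x(t)$ as the function $(x,A(t))$ of a connection $\partial_t+A(t)$ on the formal disc. Since $\hbar\kappa=1-p$, the unscaled operator $J^y_{(n)}$ ($n\ge0$) reduces to the infinitesimal gauge transformation
\begin{equation}\label{gauge}
\delta A=[\partial_t+A,\;t^ny].
\end{equation}
So on functions of $A$, the reduction of $d$ is the Chevalley differential of $\mfn[[t]]$.

The map $C_{+,R}\otimes C_{-,R}\to C_R$, $a\otimes b\mapsto a_{(-1)}b$, commutes with $d$. It is bijective by Nakayama's lemma: it is bijective modulo $p$, and it respects the grading in which $J^x,\varphi_\alpha,\varphi^\alpha$ have degrees $1,1,0$, whose pieces have finite rank. The augmentation $j^x\mapsto(f,x)$, $\hbar\varphi_\alpha\mapsto0$ of $C_{+,R}$ therefore gives a retraction of complexes
\[
\pr:C_R\longrightarrow C_{-,R}.
\]
Over $\mbQ$ it induces the inverse of $H(C_-)\cong H(C)$. Modulo $p$, it restricts functions of $A$ to the space of operators $\partial_t+f+b(t)$ with $b\in\mfb[[t]]$. The coordinate ring of this space is $P:=\overline{C^0_{-,R}}$.

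Put $\mcW_R:=\mcW^\kappa\cap C^0_{-,R}$. This is a saturated sublattice, so $\overline{\mcW}_R\subset P$.

\begin{prop}\label{universal}
The lattice $\mcW_R$ is stable under the group scheme $\Aut$. Its reduction is, $\Aut$-equivariantly, the ring $\mcO(\mathrm{Op})$ of functions on the scheme of opers on the formal disc.
\end{prop}

\begin{proof}
The transformation rules of the $j^x$ have coefficients in $R$. By \eqref{anomaly}, they reduce to the rules for pulling back $\partial_t+f+b$ along $\phi$ and applying $\check\rho(\phi')$. It remains to identify $\overline{\mcW}_R$.

Canonical forms give a graded isomorphism $P=\mcO(N[[t]])\otimes\mcO(\mathrm{Op})$, in which the coordinates of $N[[t]]$ have positive weights. A function on $N[[t]]$ killed by $\mfn[[t]]$ is a $p$-th power. As $\overline{\mcW}_R$ is killed by $\mfn[[t]]$, it is contained in $\mcO(\mathrm{Op})$ in weights less than $p$. The two spaces have the same graded dimension, so they agree in these weights. Since $d_j\le h<p$, it follows that $u_j(0)\in\overline{\mcW}_R$. But $\overline{\mcW}_R$ is closed under products and divided derivatives. Hence it contains $\mcO(\mathrm{Op})$, and equality follows by comparing dimensions again.
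\end{proof}

We fix homogeneous lifts $w_j\in\mcW_R$ of the functions $u_j(0)$.

\subsection{The singular vector and the $p$-curvature}
Let $I$ be the kernel of $\mcW_R\to\mcW_\kappa$. It is saturated, so $\overline I\subset\overline{\mcW}_R$.

\begin{prop}\label{singular}
Let $\psi(t)$ be the $p$-curvature of $\partial_t+f+u(t)$. Then every component of $\psi(0)$ lies in $\overline I$.
\end{prop}

\begin{proof}
\emph{Step 1: one component.} Scale the vector $v$ of (W1) so that $v\in C_R$ and $\overline v\neq0$. Write $A=\sum A_nt^n$, where $A_n$ has degree $n+1$. Then $\overline v$ is a polynomial in $A_0,\dots,A_{p-1}$. The $p$-curvature of $\partial_t+A$ satisfies
\[
\psi(0)=-A_{p-1}+(\text{a polynomial in }A_0,\dots,A_{p-2}),
\]
so we may use $A_0,\dots,A_{p-2},\psi(0)$ as variables. For $1\le n<p$, the vector field \eqref{gauge} kills $\psi(0)$ and $A_0,\dots,A_{n-2}$, and it sends $A_{n-1}$ to $ny$. By descending induction on $n$, all partial derivatives of $\overline v$ with respect to $A_0,\dots,A_{p-2}$ vanish. As $\overline v$ has degree $p$, it is a linear combination of components of $\psi(0)$ and $p$-th powers of components of $A_0$. Its $T$-weight is $\theta$, so it is a nonzero multiple of $(e_\theta,\psi(0))$.

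The vector $v$ is killed by $\mfn[[t]]$, so it is a cocycle. By (W1), its class $\pr(v)\in\mcW_R$ lies in $I$. From now on let $\psi$ denote the $p$-curvature of $\nabla=\partial_t+f+b$. We have shown that $(e_\theta,\psi(0))\in\overline I$.

\emph{Step 2: the other components.} Let $x\in\overline{\mfn}_-$ and $\zeta:=\exp(-t\ad f)x$. This makes sense because $(\ad f)^hx=0$, and it satisfies $[\partial_t+f,\zeta]=0$. Consider the function
\[
F(b):=\Res\,(\zeta,u(t))\,dt\qquad(b\in\mfb((t))),
\]
where $u$ is the canonical form of $\nabla$. It is the reduction of a combination $\widetilde F$ of modes $w_{j,(n)}$ with $n\ge0$. Since $P$ is commutative, $\hbar^{-1}\widetilde F$ preserves $C^0_{-,R}$. It also preserves $I$, which is saturated. Its reduction is the Hamiltonian derivation $\delta_F$ of $P$, and thus $\delta_F\overline I\subset\overline I$.

Let $\xi\in\mfb_-\otimes P[[t]]$ be the gradient of $F$ for the residue pairing. By \eqref{bracket} and the Leibniz rule, $\delta_Fb$ is the $\mfb$-component of $[\nabla,\xi]$. The invariance of $F$ under $N((t))$ says that $[\nabla,\xi]$ is orthogonal to $\mfn((t))$, so it takes values in $\mfb$. Hence
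\[
\delta_F\nabla=[\nabla,\xi],\qquad \delta_F\psi=[\psi,\xi].
\]
A first order deformation of $\partial_t+f$ has the form $u+[\partial_t+f,y]$ with $y\in\mfn((t))$, and $\zeta$ is orthogonal to the second term. Therefore $\xi=\zeta$ at the point $b=0$, and the vector field $\delta_F$ vanishes there.

Now consider the $P$-module $U:=\{y\in\mfg\otimes P\mid(y,\psi(0))\in\overline IP\}$. It is graded, if $\mfg_i$ is given weight $p-i$. It is stable under $y\mapsto\delta_Fy+[\xi(0),y]$. So its image in $\overline\mfg$ under evaluation at $b=0$ is stable under $\ad x$, for every $x\in\overline\mfn_-$. This image contains $e_\theta$ by Step 1, so it is all of the simple Lie algebra $\overline\mfg$. The graded Nakayama lemma gives $U=\mfg\otimes P$. Finally, restrict to $b\in\mfv[[t]]$. This restriction is a retraction $P\to\overline{\mcW}_R$, so it maps $\overline IP$ onto $\overline I$.
\end{proof}

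\subsection{The simple modules}
Let $M_{\mu,R}\subset M_\mu$ be generated from $1_\mu$ by the modes of $\mcW_R$. It is a subquotient of the evident lattice in the Fock module, so its graded pieces are finite free $R$-modules. Let $Z_\mu$ be the scheme of dormant opers $t\partial_t+f+u(t)$, $u\in\mfv[[t]]$, of radius $\mu$. Its coordinate ring is graded by the powers of $t$.

\begin{thm}\label{local}
There is a canonical graded isomorphism $\mcO(Z_\mu)\cong\overline M_{\mu,R}$. If $\nabla_\mu$ is the universal oper over $Z_\mu$, then the field $Y(a,t)$ of $a\in\overline{\mcW}_R$ is multiplication by the value of $a$ on the oper $\nabla_\mu(t+\tau)$ on the disc with coordinate $\tau$.
\end{thm}

\begin{proof}
We have $a_{(n)}b\in p\mcW_R$ for $a,b\in\mcW_R$ and $n\ge0$. By the commutator formula, all modes commute on $\overline M_{\mu,R}$. This cyclic module is therefore a commutative ring with unit $1_\mu$. The map $a\mapsto Y(a,t)1_\mu$ is a ring homomorphism compatible with divided derivatives. So it is evaluation on the oper
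\[
\nabla=\partial_t+f+\sum_jY(w_j,t)1_\mu\cdot v_j,
\]
whose coefficients generate the ring. Since $I$ acts by zero, Proposition \ref{singular} shows that $\nabla$ is dormant.

The series $Y(w_j,t)1_\mu$ has a pole of order at most $d_j$. Applying $t^{\check\rho}$ to $t\nabla$, we see that $\nabla$ is a logarithmic oper, and that its radius depends only on the coefficients of $t^{-d_j}$. These coefficients can be computed in the Fock module, where they are those of $\partial_t+f+(\check\rho-\mu)/t$. The latter oper has logarithmic form $t\partial_t+f-\mu$. So $\nabla$ has radius $\mu$, and we obtain a graded surjection $\mcO(Z_\mu)\to\overline M_{\mu,R}$.

Let $t\partial_t+A$ be the constant oper in $Z_\mu$. A first order variation $t^ny$, with $y\in\overline\mfv$ and $n\ge1$, changes its $p$-curvature by $t^n((n+\ad A)^{p-1}-1)y$. Up to sign, this is the projection of $y$ to the kernel of the semisimple operator $n+\ad A$, and this kernel has dimension $m_n$. The height filtration and $\mfg=\mfv+[f,\mfg]$ give $\overline\mfg=\overline\mfv+(n+\ad A)\overline\mfg$, so the projection is surjective. Hence $\mcO(Z_\mu)$ has a system of generators with $\ell-m_n$ members in degree $n$. By (W2), its graded dimension is at most that of $M_\mu$, and the surjection is bijective.
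\end{proof}

Since $\mcW_R$ is $\Aut$-stable, the coordinate change formula for modules \cite[\S\,7.3]{FBZ} shows that $M_{\mu,R}$ is $\Aut$-stable and that this isomorphism is equivariant. Here rescalings act through the degree, so $1_\mu$ is fixed. For $\mu=\varepsilon$ the series $Y(w_j,t)1_\varepsilon$ have no poles, so $\nabla_\varepsilon$ has no singularity.

\section{Coinvariants and dormant opers}\label{s:coinv}

In this section we globalize Theorem \ref{local}. The outcome is a surjection from $\pi_*\mcO$ onto the reduction of a lattice in $\mbV_g(\vec\mu)$.

\subsection{Integral coinvariants}\label{ss:charts}
By a \emph{chart} we mean an affine scheme $S$, \'etale over $\Mbar_{g,r,R}$, together with the following data on its curve $X$: auxiliary smooth sections $x_{r+1},\dots,x_{r+s}$ such that all the $x_i$ are disjoint and $D=\sum_{i\le r+s}x_i$ is relatively ample, and a formal coordinate $t_i$ at each $x_i$. Charts cover $\Mbar_{g,r,R}$. Put $\mu_i:=\varepsilon$ for $i>r$ and
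\[
X^\circ:=X\setminus D,\qquad M:=\mcO(S)\otimes_R\bigotimes_{i=1}^{r+s}M_{\mu_i,R}.
\]

Give $X/S$ the log structure coming from its nodes only. The formal logarithmic neighborhood of the diagonal is a family of formal discs over $X$. At a smooth point with coordinate $x$, its second projection is $x\mapsto x+\tau$. At a node with branch coordinates $x,y$, it is $(x,y)\mapsto(x(1+\tau),y(1+\tau)^{-1})$. In both cases $\omega$ pulls back to the module generated by $d\tau$.

Twisting $\mcW_R$ by the $\Aut$-torsor of coordinates on these discs gives a sheaf $\msW$ on $X$. It is the union of vector bundles $\msW_{\le n}$ with successive quotients $\mcW_{R,n}\otimes\omega^{-n}$. An oper $\nabla$ on $X^\circ$, over any $\mcO(S)/p$-algebra, pulls back to a family of opers on the discs. By Proposition \ref{universal}, each element $\sigma$ of
\[
\mathcal L:=\Gamma(X^\circ,\msW\otimes\omega)
\]
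therefore has a value $\sigma(\nabla)$, which is a section of $\omega$.

The module $\mathcal L$ acts on $M$. We expand $\sigma$ at each $x_i$, let $a\otimes t_i^ndt_i$ act as $a_{(n)}$ on the $i$-th factor, and sum over $i$. By (W2), the results of \cite{DGT1,DGT2,DGT3} apply to $\mcW_\kappa$. They are stated over $\mathbb C$, but coinvariants commute with extension of the ground field. They give the following.

\begin{itemize}
\item[(W4)] There is a vector bundle $\mbV_g(\vec\mu)$ on $\Mbar_{g,r,\mbQ}$. On each chart it is a quotient of $M_\mbQ$, compatibly with changes of coordinates and insertion of vacuum vectors. Over the locus of smooth curves it equals $(M/\mathcal LM)_\mbQ$. Along each gluing map, $m\mapsto(m\otimes1_\nu\otimes1_{\nu^*})_{\nu\in\Delta}$ induces a factorization isomorphism. The ranks for $(g,r)=(0,3)$ are the fusion coefficients.
\end{itemize}

Write $\rk_g(\vec\mu)$ for the rank of $\mbV_g(\vec\mu)$, and let $\mbL_S$ be the image of $M$ in $\Gamma(S_\mbQ,\mbV_g(\vec\mu))$. Smooth curves are dense in $S_\mbQ$, so $\mbL_S$ is a quotient of $Q:=M/\mathcal LM$.

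\subsection{The comparison map}

\begin{prop}\label{comparison}
The $\mcO(S)$-module $\mbL_S$ is finitely generated, and there is a natural surjection
\[
\Gamma(S_{\mbF_p},\pi_*\mcO_{\Dop_{g,\vec\mu}})\longrightarrow\overline{\mbL}_S.
\]
In particular, $\rk_g(\vec\mu)\le\deg_g(\vec\mu)$.
\end{prop}

\begin{proof}
\emph{Finite generation.} Choose $n_0>0$ with $H^1(X,\msW_{\le d_j}\otimes\omega(n_0D))=0$ for all $j$. For $n>n_0$ and any $i$, there is a section $\sigma$ of $\msW_{\le d_j}\otimes\omega$ on $X^\circ$ whose expansions, up to poles of order at most $n_0$, are $w_j\otimes t_i^{-n}dt_i$ at $x_i$ and zero at the other points. It acts as $w_{j,(-n)}$ on the $i$-th factor, plus operators which raise the degree by less. By induction on the degree in $M$, it suffices to show that each graded module
\[
M_{\mu,R}\Big/\sum_{j,\;n>n_0}w_{j,(-n)}M_{\mu,R}
\]
vanishes in large degrees. Its reduction is a ring generated by the coefficients of a dormant oper whose $u_j$ are Laurent polynomials of bounded degree. By \eqref{leading}, this ring is finite dimensional. Nakayama's lemma, applied in each degree, proves the claim. So $Q$ and $\mbL_S$ are finitely generated.

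\emph{The surjection.} By Theorem \ref{local}, $\overline M$ is a ring, generated over $\mcO(S)/p$ by the coefficients of dormant opers $\nabla_i$ on the discs at the $x_i$. An element $\sigma\in\mathcal L$ acts as multiplication by $\sum_i\Res\sigma(\nabla_i)$. So $\overline Q$ is the quotient ring in which all these sums vanish.

We claim that, over $\overline Q$, the $\nabla_i$ are the expansions of an oper on $X^\circ$. As $X^\circ$ is affine, all the torsors of \S\,\ref{ss:canonical} have sections on it. Suppose that an oper $\nabla$ on $X^\circ_{\overline Q}$ agrees with every $\nabla_i$ in the coordinates $u_j$ with $d_j<n$. Fix $j$ with $d_j=n$. By \eqref{change}, the differences $\phi_i:=(u_j(\nabla_i)-u_j(\nabla))\,dt_i^n$ are Laurent sections of $\omega^n$. Given $\zeta\in\Gamma(X^\circ,\omega^{1-n})$, lift $w_j\otimes\zeta$ to a section $\sigma$ of $\msW_{\le n}\otimes\omega$ on $X^\circ$. Functions of weight less than $n$ take the same values on $\nabla$ and $\nabla_i$. Hence
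\[
\sum_i\Res\zeta\phi_i=\sum_i\Res\sigma(\nabla_i)-\sum_i\Res_{x_i}\sigma(\nabla)=0,
\]
where the last sum vanishes by the residue theorem.

It follows that the $\phi_i$ are the expansions of a section of $\omega^n$ on $X^\circ_{\overline Q}$. Indeed, for $e\gg0$ we have $H^0(\omega^n(-eD))=0$, and $H^1(\omega^n(-eD))$ is dual to $H^0(\omega^{1-n}(eD))$, compatibly with every base change. So for each such $e$ there is a unique section matching the $\phi_i$ to order $e$, and uniqueness makes it independent of $e$. We correct $\nabla$ by these sections, for all $j$ with $d_j=n$, and choose its higher coordinates arbitrarily. Induction on $n$ proves the claim.

The resulting oper is unique. Its expansions show that it extends to $(X,x_1,\dots,x_r)_{\overline Q}$, with radii $\vec\mu$ and no singularity at the auxiliary points. Its $p$-curvature vanishes to infinite order along the ample divisor $D$, so it is zero. We obtain a ring homomorphism $\Gamma(S_{\mbF_p},\pi_*\mcO)\to\overline Q$. Its image contains the coefficients of the $\nabla_i$, so it is surjective. Now compose with $\overline Q\to\overline\mbL_S$. The inequality follows from Nakayama's lemma.
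\end{proof}

\section{Comparison of the fusion rules}\label{s:fusion}

We now show that the inequality of Proposition \ref{comparison} is an equality. In \S\S\,\ref{ss:Wside}--\ref{ss:bound} we assume $p>h+1$, so that $\gamma:=\check\rho+\check\theta$ belongs to $\Delta$.

\subsection{Fusion with $M_\gamma$}\label{ss:Wside}
Let $m$ be the number of long roots divided by $h$, which is also the number of long simple roots. For $\mu\in\Delta$, let $n_\mu$ be the number of long roots $\beta$ with $\beta(\mu)\equiv1\pmod p$.

If $\beta$ is long, then $|\alpha(\check\beta)|\le1$ for all roots $\alpha\ne\pm\beta$. This gives the following alternative for $\mu\in\Delta$.
\begin{itemize}
\item[$(\dagger)$] If $\beta(\mu)\not\equiv1\pmod p$, then $\mu-\check\beta$ lies in the closed alcove. Otherwise $\mu-\check\beta$ is the image of $\mu$ under a reflection in $W\ltimes p\check Q$.
\end{itemize}

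\begin{lemma}\label{Wfusion}
For $\mu,\nu\in\Delta$,
\[
\rk_0(\gamma,\mu^*,\nu)=\begin{cases}m-n_\mu&\text{if }\mu=\nu,\\1&\text{if $\mu-\nu$ is a short coroot},\\0&\text{otherwise.}\end{cases}
\]
This nonnegative symmetric matrix is irreducible.
\end{lemma}

\begin{proof}
The weights of the representation of the dual group with highest weight $\check\theta$ are the short coroots, each once, and zero with multiplicity $m$. For $\eta\in\Delta$, Weyl's character formula gives
\[
\frac{s_{\gamma\eta}}{s_{\varepsilon\eta}}\,s_{\nu\eta}=m\,s_{\nu\eta}+\sum_{\beta\text{ long}}s_{\nu-\check\beta,\eta}.
\]
The function $\nu\mapsto s_{\nu\eta}$ is alternating under $W\ltimes p\check Q$, so it vanishes on the walls. The formula now follows from $(\dagger)$ and (W3).

Let $\mu=\check\rho+\lambda\in\Delta$ with $\lambda\ne0$. The dominant coweight $\lambda$ lies in $\check Q$, so it is not minuscule, and $\theta(\lambda)\ge2$. Let $\beta$ be the lowest root in the orbit of $\theta$ under the stabilizer of $\lambda$. Then $\beta$ is long and positive, $\beta(\lambda)\ge2$, and $\alpha_i(\check\beta)\le0$ whenever $\alpha_i(\lambda)=0$. It follows that $\lambda-\check\beta$ is dominant. As $\theta(\check\beta)\ge0$, we get $\mu-\check\beta\in\Delta$. By induction on height, every $\mu$ is joined to $\varepsilon$ by nonzero entries of the matrix.
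\end{proof}

\subsection{A normal form on the projective line}
The next lemma adapts \cite[Proposition 9.2.1]{Fr}; for $\eta=\varepsilon$, compare \cite[Lemma 3.2.2]{Wak1}. Let $K$ be a $k$-algebra.

\begin{lemma}\label{apparent}
A dormant oper over $K[[t]]$ of radius $\eta\in\Delta$ is equivalent, under $B(K((t)))$, to an operator
\[
\partial_t+\sum_it^{\alpha_i(\eta)-1}f_{\alpha_i}+b(t),\qquad b(t)\in\mfb\otimes K[[t]].
\]
\end{lemma}

\begin{proof}
After a constant conjugation, the oper is $t\partial_t+f-\eta+\sum_{n\ge1}t^nb_n$ with $b_n\in\mfb\otimes K$. An element of $N(K[[t]])$ congruent to $1+t^ny$ modulo $t^{n+1}$ changes $b_n$ by $-(n+\ad(f-\eta))y$. Restrict this operator to the span of the $e_\alpha$ with $\alpha(\eta)>n$, and project back to that span. The result is triangular with diagonal entries $\alpha(\eta)-n$, which are nonzero modulo $p$. So, by induction on $n$, we can make the coefficient of each $e_\alpha$ divisible by $t^{\alpha(\eta)}$.

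Applying $t^{-\eta}$ now gives $t\partial_t+\sum_it^{\alpha_i(\eta)}f_{\alpha_i}+y+tb(t)$ with $y\in\mfn\otimes K$. Dormancy implies $y^{[p]}=y$. The operation $[p]$ is nilpotent on $\mfn\otimes K$, so $y=0$.
\end{proof}

Mark the points $z=\infty,\frac12,-\frac12$ on $\mathbb P^1$, and put $\partial:=(z^2-\frac14)\partial_z$. This is the Euler vector field of the coordinate $(z-\frac12)/(z+\frac12)$, so $\partial^p=\partial$. Let $L$ be the centralizer of $\check\theta$, and let $W_L$, $N_L$, $\mfv_L$ be the analogues of $W$, $N$, $\mfv$ for $L$. We identify $\mfv_L$ with $\mft/W_L$, and we regard $\theta$ as a character of $\mfb$.

\begin{lemma}\label{normal}
A dormant oper on this pointed curve over $K$, of radius $\gamma$ at $\infty$, can be written on $\mathbb A^1$ as
\begin{equation}\label{family}
\nabla_{a,c}=\partial+f+z\check\theta+a+c\,e_\theta,\qquad a\in\mfv_L\otimes K,\quad c\in K,\quad c\,\theta(a)=0.
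\end{equation}
\end{lemma}

\begin{proof}
Write the oper as $\partial+f+b(z)$ with $b\in\mfb\otimes K[z]$, and put $t=1/z$. The vector field $\partial$ does not vanish at $\infty$. By Lemma \ref{apparent}, the operator becomes regular at $\infty$ after applying $z^{\check\theta}y$ for some $y\in N(K((t)))$. We may multiply $y$ on the left by $z^{-\check\theta}N(K[[t]])z^{\check\theta}$. After changing $b$, we may also multiply it on the right by $N(K[z])$. For a positive root $\alpha\ne\theta$ we have $\alpha(\check\theta)\in\{0,1\}$, so $K((t))=t^{\alpha(\check\theta)}K[[t]]+K[z]$. For $\alpha=\theta$, only the term $z^{-1}$ is missing. By induction on height, we may thus assume that $y=\exp(cz^{-1}e_\theta)$ with $c\in K$.

Decompose $b=b_0+b_1+b_2e_\theta$ according to the weights $0,1,2$ of $\check\theta$. The transformed operator is
\[
\partial+\Ad(z^{\check\theta}y)f+\Bigl(b_0-\bigl(z-\tfrac1{4z}\bigr)\check\theta\Bigr)+zb_1+\Bigl(z^2b_2-cz\,\theta(b_0)+c\bigl(z^2-\tfrac14\bigr)\Bigr)e_\theta.
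\]
The term $\Ad(z^{\check\theta}y)f$ is regular at $\infty$, because $[e_\theta,f_{\alpha_i}]=0$ when $\alpha_i(\check\theta)=0$, and $[e_\theta,[e_\theta,f_{\alpha_i}]]=0$ when $\alpha_i\neq\theta$. Regularity of the other terms gives $b_0=z\check\theta+a$ with $a$ constant, $b_1=0$, $b_2=c$, and $c\,\theta(a)=0$. Finally, $N_L$ fixes $\check\theta$, $e_\theta$, and the $f_{\alpha_i}$ which are not in $\mathrm{Lie}(L)$. So conjugation by $N_L(K)$ brings $a$ into $\mfv_L\otimes K$.
\end{proof}

\subsection{An upper bound}\label{ss:bound}

\begin{prop}\label{bound}
For all $\mu,\nu\in\Delta$, we have $\deg_0(\gamma,\mu^*,\nu)\le\rk_0(\gamma,\mu^*,\nu)$.
\end{prop}

\begin{proof}
The residues of \eqref{family} at $z=\pm\frac12$ are $\pm A_\pm$, where $A_\pm:=f+a\pm\frac12\check\theta+ce_\theta$. Since $N$ fixes $e_\theta=v_\ell$,
\begin{equation}\label{residues}
P_j(A_\pm)=P_j\bigl(a\pm\tfrac12\check\theta\bigr)+\delta_{j\ell}\,c,
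\end{equation}
where on the right $a$ is viewed in $\mft/W_L$. Let $Y\subset\mft/W_L\times\mathbb A^1$ be the closed subscheme on which
\[
c\,\theta(a)=0,\qquad\chi(A_+)=\chi(\mu),\qquad\chi(A_-)=\chi(\nu),\qquad\nabla_{a,c}\text{ is dormant}.
\]
Lemma \ref{normal}, applied to the universal oper, gives a morphism from the finite scheme $\Dop_{0,(\gamma,\mu^*,\nu)}$ to $Y$. It is a monomorphism, because $(a,c)$ determines the oper. So it suffices to bound the length of $Y$.

On the locus $c=0$, the equation $\chi(A_+)=\chi(\mu)$ defines a reduced scheme, since $\mu$ is regular. Its points are given by $a+\frac12\check\theta=w\mu$, and they correspond bijectively to the long roots $\beta=w^{-1}\theta$. At such a point,
\begin{equation}\label{split}
\theta(a)=\beta(\mu)-1,\qquad\chi(A_-)=\chi(\mu-\check\beta).
\end{equation}
On the locus $\theta(a)=0$, the reflection $s_\theta$ exchanges $a\pm\frac12\check\theta$, so $\chi(A_+)=\chi(A_-)$.

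Suppose that $\mu\ne\nu$. Then $\theta(a)$ is invertible on $Y$, and so $c=0$ on $Y$. By \eqref{split} and $(\dagger)$, $Y$ is empty unless $\nu=\mu-\check\beta$ for a long root $\beta$, and then it has length at most one. This is the required bound. For $\mu=\nu$ we proceed in three steps.

\emph{Step 1: $\theta(a)=0$ on the scheme $Y$.} This is clear where $c$ is invertible. At a closed point of $Y$ with $c=0$, \eqref{split} and $(\dagger)$ show that $\theta(a)$ vanishes. The map $\mft\to\mft/W_L$ is \'etale over this point, so on the local ring of $Y$ we may lift $a$ to $\mft$. By \eqref{residues}, the elements
\[
a-\tfrac12\check\theta\qquad\text{and}\qquad s_\theta\bigl(a+\tfrac12\check\theta\bigr)=a-\tfrac12\check\theta-\theta(a)\check\theta
\]
have the same image in $\mfc$. They agree and are regular at the closed point. Since $\mft\to\mfc$ is \'etale there, they are equal.

\emph{Step 2: the residue equation.} Let $\Sigma:=(\ker\theta)/W_L\times\mathbb A^1$. This is an affine space of dimension $\ell$. Grade it by giving $c$ degree $h$, so that the product of the degrees of its coordinates is $h|W_L|$. Let $Y'\subset\Sigma$ be defined by $\chi(A_+)=\chi(\mu)$. By Step 1, $Y\subset Y'$. By \eqref{residues}, the equations of $Y'$ have top homogeneous parts $P_j(a)+\delta_{j\ell}c$, of degrees $d_j$.

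These parts vanish simultaneously only at the origin. To see this, let $0\ne a\in\mft(k)$ satisfy $P_j(a)=0$ for $j<\ell$, and let $\zeta$ be a primitive $h$-th root of unity. Then $\chi(\zeta a)=\chi(a)$, so $\zeta a=wa$ for some $w\in W$. This $w$ normalizes the stabilizer $W_a$. As $p\nmid|W|$, it also has an eigenvector in $\mft_{\mathbb C}^{W_a}$ whose eigenvalue has order $h$. That eigenvector is killed by $P_1,\dots,P_{\ell-1}$, so it is regular by \cite[\S\,9]{Ko}. Hence $W_a=1$, and in particular $\theta(a)\ne0$.

The top parts therefore form a regular sequence, and
\[
\operatorname{length}Y'=\frac{d_1\cdots d_\ell}{h\,|W_L|}=\frac{|W|}{h\,|W_L|}=m.
\]
By \eqref{split}, exactly $n_\mu$ points of $Y'$ have $c=0$. It remains to show that $Y\ne Y'$ near each of them.

\emph{Step 3: the points with $c=0$.} Let $\psi(z)$ be the $p$-curvature of $\nabla_{a,c}$ over $\Sigma$. On $\Sigma$, the element $f_\theta$ commutes with $f$ and $a$. Where $c$ is invertible, a computation in $\mathfrak{sl}_2$ gives
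\[
\exp(zf_\theta/c)\cdot\nabla_{a,c}=\partial+f+a+ce_\theta+f_\theta/(4c).
\]
This operator has constant $p$-curvature. Thus $c\,\psi'(z)=-[f_\theta,\psi(z)]$, and by density this holds on all of $\Sigma$. Pairing with $e_\theta$ at $z=\frac12$ gives
\begin{equation}\label{drop}
(\check\theta,A_+^{[p]}-A_+)=-c\,\bigl(e_\theta,\psi'(\tfrac12)\bigr).
\end{equation}

Let $(\mcO,\mfm)$ be the completed local ring of $\Sigma$ at a point of $Y'$ with $c=0$, and let $J'\subset\mcO$ be the ideal of $Y'$. As in Step 1, we may assume that $a\in\mft\otimes\mcO$, after a conjugation by $N_L(\mcO)$ which preserves \eqref{drop}. Modulo $\mfm$ we have $A_+=f+w\mu$, which is regular semisimple. Hence $A_+=\Ad(y)\xi$, where $\xi\in\mft\otimes\mcO$ lifts $w\mu$ and $y\in G(\mcO)$ reduces to an element of $N_-(k)$.

The $\ell$ coordinates of $\xi^{[p]}-\xi$ generate $J'$. They are a basis of $J'/\mfm J'$, because $J'$ has height $\ell$. Since $y$ reduces into $N_-$, the left side of \eqref{drop} is congruent to $\theta(\xi^{[p]}-\xi)$ modulo $\mfm J'$. So it does not lie in $\mfm J'$. As $c\in\mfm$, we conclude that $(e_\theta,\psi'(\frac12))\notin J'$. This function vanishes on $Y$, so $Y\neq Y'$ near the point. Therefore $\operatorname{length}Y\le m-n_\mu$.
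\end{proof}

\subsection{Equality for all radii}

\begin{thm}\label{ranks}
For every $p>h$ and all $g,\vec\mu$, we have $\deg_g(\vec\mu)=\rk_g(\vec\mu)$.
\end{thm}

\begin{proof}
By Theorem \ref{A}, \eqref{gluing} and (W4), both sides satisfy the same gluing rules. So it suffices to treat $(g,r)=(0,3)$.

Suppose that $p=h+1$. Then $\Delta=\{\varepsilon\}$, since $\theta(\lambda)\ge2$ for nonzero dominant $\lambda\in\check Q$. By Lemma \ref{apparent}, a dormant oper on $(\mathbb P^1,0,1,\infty)$, over any ring, has no singularity at $1$. Its canonical form $t\partial_t+f+u$ is therefore constant, and it is determined by the radius at $0$. Thus $\deg_0(\varepsilon,\varepsilon,\varepsilon)\le1=\rk_0(\varepsilon,\varepsilon,\varepsilon)$, and Proposition \ref{comparison} gives equality.

Now let $p>h+1$. For $\eta\in\Delta$, consider the matrices
\[
\mathsf A_\eta:=(\deg_0(\eta,\mu^*,\nu))_{\mu,\nu},\qquad\mathsf B_\eta:=(\rk_0(\eta,\mu^*,\nu))_{\mu,\nu}.
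\]
By Proposition \ref{comparison}, $\mathsf A_\eta-\mathsf B_\eta$ has nonnegative entries, and by Proposition \ref{bound}, $\mathsf A_\gamma=\mathsf B_\gamma$. This last matrix is irreducible by Lemma \ref{Wfusion}. By the Perron--Frobenius theorem, it has a row eigenvector $\mathsf x$ with positive entries and a simple eigenvalue $\lambda_\gamma$.

The gluing rules on $\Mbar_{0,4}$ show that the $\mathsf A_\eta$ commute. Hence $\mathsf x\mathsf A_\eta=\lambda_\eta\mathsf x$ for some scalars $\lambda_\eta$. The entry $(\mathsf x\mathsf A_\eta)_\nu$ is symmetric in $\eta$ and $\nu$, so $\lambda_\eta=\lambda_\gamma\mathsf x_\eta/\mathsf x_\gamma$. The same argument applies to the $\mathsf B_\eta$ and gives the same eigenvalues. Thus $\mathsf x(\mathsf A_\eta-\mathsf B_\eta)=0$, and positivity forces $\mathsf A_\eta=\mathsf B_\eta$.
\end{proof}

\section{The cohomological field theory}\label{s:cohft}

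In this last section we complete the proofs of Theorems \ref{B} and \ref{C}.

\subsection{The bundle over $R$}\label{ss:proofB}

\begin{proof}[Proof of Theorem \ref{B}]
Assertion (i) is Theorem \ref{local}.

Let $S$ be a chart. Near a point of characteristic $p$, Proposition \ref{comparison} shows that $\mbL_S$ is generated by $\deg_g(\vec\mu)$ elements. By Theorem \ref{ranks}, this number is its generic rank. As $S$ is regular, $\mbL_S$ is free near that point. It is locally free on $S_\mbQ$ by (W4). So $\mbL_S$ is a vector bundle, and the surjection of Proposition \ref{comparison} is an isomorphism.

The lattice $\mbL_S$ and this isomorphism commute with \'etale base change. They do not depend on the coordinates $t_i$, by the equivariance noted after Theorem \ref{local}. Adding auxiliary points gives an inclusion of lattices which is compatible with the isomorphisms modulo $p$. By Nakayama's lemma, this inclusion is an equality. \'Etale locally, any two choices of auxiliary points can be compared through a third choice disjoint from both. Hence the $\mbL_S$ glue to a vector bundle $\mbV_g(\vec\mu)_R$, and we obtain (ii).

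The factorization map $m\mapsto(m\otimes1_\nu\otimes1_{\nu^*})_\nu$ sends the lattice into the sum of the lattices. Modulo $p$, it sends each polynomial in the coefficients of the $\nabla_i$ to the same polynomial. So its reduction is the isomorphism induced by \eqref{gluing}. A map of vector bundles which is an isomorphism over both $\mbQ$ and $\mbF_p$ is an isomorphism over $R$. This proves (iii).
\end{proof}

\subsection{The Chern character}\label{ss:proofC}

\begin{proof}[Proof of Theorem \ref{C}]
By (W2), $\mcW_\kappa$ is of CohFT-type in the sense of \cite{DGT3}. According to \cite[Theorem 1 and Corollary 1]{DGT3}, the classes $\ch(\mbV_g(\vec\mu))$ form a semisimple CohFT with the stated basis, metric and identity. They are given by the stated sum over graphs, with $\rk$ in place of $\deg$.

The stacks $\Mbar_{g,r,R}$ and their products are smooth and proper over $R$. For $l\ne p$, specialization identifies the $\overline\mbQ_l$-cohomology of their geometric fibers \cite[\S\,3]{BE}. It respects pull-backs, and the classes of bundles and cycles defined over $R$. By Theorem \ref{B}, it takes $\ch(\mbV_g(\vec\mu))$ to $\ch(\pi_*\mcO_{\Dop_{g,\vec\mu}})$. This proves the CohFT axioms and the graph formula.

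By Theorem \ref{A}, the correlators of $\Lambda_G$ are the numbers $\deg_g(\vec\mu)$. The standard formula for a semisimple fusion ring expresses these as
\[
\sum_\xi\Bigl(\sum_{\mu\in\Delta}\xi(\mu)\xi(\mu^*)\Bigr)^{g-1}\prod_i\xi(\mu_i),
\]
where $\xi$ runs over its characters. By (W3), the characters are $\xi(\mu)=s_{\mu\nu}/s_{\varepsilon\nu}$, and $\xi(\mu^*)$ is the complex conjugate of $\xi(\mu)$. Orthogonality of the characters of $\check Q/p\check Q$ gives $\sum_{\mu\in\Delta}|s_{\mu\nu}|^2=1$. This yields \eqref{verlinde}.
\end{proof}

\begin{exa}
For $(g,r)=(0,4)$, the moduli space is a projective curve, possibly empty or nonreduced. Theorem \ref{C} and Riemann--Roch on $\Mbar_{0,4}=\mathbb P^1$ give, for every $G$,
\[
\chi(\mcO_{\Dop_{0,\vec\mu}})=\deg_0(\vec\mu)\Bigl(1+\sum_i\mathsf a_{\mu_i}\Bigr)-\sum_{\{ij|i'j'\}}\sum_{\nu\in\Delta}\mathsf a_\nu\deg_0(\mu_i,\mu_j,\nu)\deg_0(\mu_{i'},\mu_{j'},\nu^*),
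\]
where $\{ij|i'j'\}$ runs over the three partitions of $\{1,2,3,4\}$ into pairs. For $G=\mathrm{PGL}_2$ and $p=5$ we have $\Delta=\{\varepsilon,\gamma\}$ and $\mathsf a_\gamma=-\frac15$. If all four radii are $\gamma$, the degree is $2$ and $\chi(\mcO)=\frac25+\frac35=1$.
\end{exa}

\begin{rema}
Let $G$ be any split semisimple group whose simple factors have Coxeter numbers less than $p$. The stack of $G$-do'pers of \cite{Wak1} is the fiber product over $\Mbar_{g,r}$ of our stacks for the adjoint simple factors and a stack $\mathfrak{Sp}$ of extended spin structures. This is \cite[Theorems 2.3.5, (i), and 3.3.1, (i)]{Wak1}, whose proofs need only that the center has order prime to $p$. The stack $\mathfrak{Sp}$ is smooth, it is finite and flat over $\Mbar_{g,r}$, and its degrees form a $2$d TQFT \cite[\S\,1]{Wak1}. Hence the stack of $G$-do'pers is finite and flat over $\Mbar_{g,r}$. Its degrees form the degree zero part of the tensor product of this TQFT with the CohFTs of Theorem \ref{C}.
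\end{rema}

\end{document}
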